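\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{theorem-definition}[theorem]{Theorem-Definition}
\numberwithin{equation}{section}

\newcommand{\lam}{\lambda}
\newcommand{\Pk}{\mathbb{P}^k}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\epsilon}{\varepsilon}

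\begin{document}

\title[Expanding measures and the $\lambda$-lemma]{Global stability of expanding measures and failure of the $\lambda$-lemma in holomorphic families of endomorphisms of $\Pk(\C)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in a stable family of endomorphisms of $\Pk(\C)$, every ergodic measure on the Julia set with strictly positive Lyapunov exponents moves holomorphically over the whole parameter space, and that its exponents stay strictly positive. A single lamination carries all these measures at all parameters. No assumption on the entropy or on the postcritical set is needed. This extends a theorem of Bianchi and Rakhimov on measures of entropy larger than $(k-1)\log d$. We deduce that a stable family with one hyperbolic parameter consists entirely of hyperbolic maps. Both results also hold for polynomial-like maps of large topological degree.

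We then show that the motion does not extend, in general, to the whole Julia set. For all $k\ge 2$ and $d\ge2$ we give an explicit stable family whose Julia sets do not move holomorphically, and whose elements are not all conjugate on their Julia sets. The same family shows that our first result fails if one Lyapunov exponent is allowed to vanish.
\end{abstract}

\maketitle

\subsection*{Notation}
We write $\B(r)\subset\C^k$ and $\D(r)\subset\C$ for the open ball and disc of centre $0$ and radius $r$. Distances and norms of differentials refer to the Fubini--Study metric on $\Pk=\Pk(\C)$ and to the Euclidean metric on $\C^k$. If a linear map $A$ is not invertible we set $\|A^{-1}\|=+\infty$. All invariant measures are probability measures.

\section{Introduction}

In a holomorphic family of rational maps, a holomorphic motion of the repelling cycles extends to a holomorphic motion of the Julia sets, which conjugates the dynamics. This follows from the $\lam$-lemma of Ma\~n\'e--Sad--Sullivan \cite{MSS83} and Lyubich \cite{Ly83}. For endomorphisms of $\Pk$, a theory of stability was developed by Berteloot, Bianchi, and Dupont \cite{BBD18,B19}, and completed by Berteloot--Buff \cite{BB25} and Bianchi--Ji--Xie \cite{BJX26}. When $k\geq2$, limits of disjoint graphs can meet without being equal. The motion constructed in \cite{BBD18} is therefore only defined almost everywhere for the measure of maximal entropy, and one is led to ask how much of the Julia set really moves.

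The best answer so far is due to Bianchi and Rakhimov \cite{BR22}. They proved that, in a stable family of algebraic degree $d$, the ergodic measures of entropy larger than $(k-1)\log d$ can be followed over the whole parameter space. For a measure on the Julia set which merely has strictly positive Lyapunov exponents, they need to assume that it does not charge the postcritical set, and they obtain a motion on a neighbourhood of the initial parameter which depends on the measure \cite[Theorem 3.11]{BR22}. The difficulty is that the smallest exponent could reach zero along the motion. It is present even for uniformly expanding Julia sets. Hyperbolicity is known to propagate in stable families of polynomial skew products \cite{AB23}, but the question was left open for general families, see the introduction of \cite{BrR24}. For H\'enon maps, the motion of invariant measures and the propagation of hyperbolicity are due to Berger and Dujardin \cite{BeD17}.

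We prove here that the smallest exponent never reaches zero, so that all measures with strictly positive exponents move globally and hyperbolicity propagates. We also prove that the whole Julia set need not move.

\subsection{Definitions and results}
We state the results for endomorphisms of $\Pk$, and refer to Theorem \ref{t:general} for polynomial-like maps. Throughout the paper, $M$ is a connected and simply connected complex manifold. Let $f(\lam,z)=(\lam,f_\lam(z))$ be a holomorphic family of endomorphisms of $\Pk$ parametrized by $M$, of algebraic degree $d\ge2$ and topological degree $d_t=d^k$. Let $\mu_\lam$ be the measure of maximal entropy of $f_\lam$, $J_\lam:=\Supp\mu_\lam$ the Julia set, and $L(\lam)$ the sum of the Lyapunov exponents of $\mu_\lam$.

Let $\cJ$ be the space of holomorphic maps $\gamma\colon M\to\Pk$ with $\gamma(\lam)\in J_\lam$ for every $\lam$, with the topology of local uniform convergence. We identify $\gamma$ with its graph $\Gamma_\gamma$, and set
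\[
p_\lam(\gamma):=\gamma(\lam),\qquad (\cF\gamma)(\lam):=f_\lam(\gamma(\lam)).
\]
Let $C_f$ be the critical set of $f$, and $\cJ_s\subset \cJ$ the set of graphs meeting its grand orbit $\bigcup_{m,n\ge0}f^{-m}(f^n(C_f))$. An \emph{acritical equilibrium web} is a compactly supported $\cF$-invariant measure $\cM$ on $\cJ$ such that $\cM(\cJ_s)=0$ and $(p_\lam)_*\cM=\mu_\lam$ for all $\lam$.

\begin{theorem-definition}[{\cite{BBD18,B19,BB25}, see \cite[Theorem 1.2]{BJX26}}]\label{t:stable}
The function $L$ is pluriharmonic on $M$ if and only if the repelling cycles contained in $J_\lam$ move holomorphically over $M$, if and only if there is an acritical equilibrium web. The family is then called \emph{stable}.
\end{theorem-definition}

\begin{definition}
An \emph{expanding measure} of $f_\lam$ is an ergodic $f_\lam$-invariant measure supported on $J_\lam$ whose Lyapunov exponents are all strictly positive.

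As in \cite{BR22}, a \emph{dynamical lamination} is a set of pairwise disjoint graphs in $\cJ\setminus\cJ_s$ which $\cF$ maps $d_t$-to-$1$ onto itself.
\end{definition}

\begin{theorem}\label{t:main}
Let $(f_\lam)_{\lam\in M}$ be a stable family of endomorphisms of $\Pk$. There is a Borel set $\cL\subset\cJ$, with $\cF(\cL)\subset\cL$, such that:
\begin{enumerate}
\item the graphs in $\cL$ are pairwise disjoint and, for every $\lam\in M$, the map $p_\lam$ is a homeomorphism from $\cL$ onto a Borel set $X_\lam\subset J_\lam$;
\item $\nu(X_\lam)=1$ for every $\lam\in M$ and every expanding measure $\nu$ of $f_\lam$;
\item for all $\lam,\lam'\in M$, the topological conjugacy $h_{\lam,\lam'}:=p_{\lam'}\circ p_\lam^{-1}\colon X_\lam\to X_{\lam'}$ induces a bijection between the expanding measures of $f_\lam$ and those of $f_{\lam'}$;
\item $\cL\setminus\cJ_s$ is a dynamical lamination, and $\nu(p_\lam(\cL\setminus\cJ_s))=1$ for every $\lam\in M$ and every expanding measure $\nu$ of $f_\lam$ which gives no mass to $\bigcup_{n\ge0}f_\lam^n(C_{f_\lam})$.
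\end{enumerate}
\end{theorem}

An ergodic measure of entropy larger than $(k-1)\log d$ is supported on $J_\lam$, gives no mass to hypersurfaces, and has strictly positive exponents \cite{dT08,DS10,Du12}. So (4) contains the main theorem of \cite{BR22} (Theorem 1.3 there). The restriction on $\nu$ in (4) is forced by the definition of a dynamical lamination, and is absent from (2) and (3).

A compact set $E\subset J_\lam$ with $f_\lam(E)\subset E$ is \emph{hyperbolic} if $\max_{x\in E}\|(D_xf_\lam^n)^{-1}\|<1$ for some $n\geq 1$. The map $f_\lam$ is hyperbolic if $J_\lam$ is.

\begin{corollary}\label{c:hyp}
In a stable family, every hyperbolic set $E\subset J_{\lam_0}$ is contained in $X_{\lam_0}$, and $h_{\lam_0,\lam}(E)$ is hyperbolic for all $\lam\in M$. If $f_{\lam_0}$ is hyperbolic, then $f_\lam$ is hyperbolic and $X_\lam=J_\lam$ for all $\lam\in M$.
\end{corollary}

We turn to the question of whether the whole Julia set always moves. A \emph{holomorphic motion of the Julia sets} over a connected open set $U\subset M$ is a set $\cH$ of pairwise disjoint holomorphic graphs over $U$ with $p_\lam(\cH)=J_\lam$ for all $\lam\in U$. We call it \emph{conjugating} if $\cF(\cH)\subset\cH$ and the induced bijections $J_\lam\to J_{\lam'}$ are continuous.

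\begin{theorem}\label{t:example}
For all $k\ge2$ and $d\ge2$ there are a stable family of endomorphisms of $\Pk$ of algebraic degree $d$, parametrized by a disc $M$, and a parameter $\lam_0\in M$, such that for every connected open neighbourhood $U$ of $\lam_0$:
\begin{enumerate}
\item the number of fixed points in $J_\lam$ is not constant on $U$;
\item there is no holomorphic motion of the Julia sets over $U$;
\item there is no Borel set $\cL$ of pairwise disjoint holomorphic graphs over $U$, with values in the Julia sets, such that $\cF(\cL)\subset\cL$ and $\nu(p_{\lam_0}(\cL))=1$. Here $\nu$ is a fixed ergodic measure on $J_{\lam_0}$, of entropy $(k-2)\log d$, which gives no mass to the postcritical set and has $k-1$ strictly positive exponents and one zero exponent.
\end{enumerate}
Moreover,
\begin{enumerate}\setcounter{enumi}{3}
\item there is no conjugating holomorphic motion of the Julia sets over any non-empty connected open subset of $M$.
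\end{enumerate}
\end{theorem}

For $k=2$ the family is
\begin{equation}\label{e:family}
f_\lam(z,w)=\big(R^2(z-z^d),\ \rho w+w^d+Rz(w-\lam)\big),\qquad \rho=e^{\pi i(\sqrt5-1)},
\end{equation}
where $R$ is large and $\lam$ ranges over a small disc. The origin is a fixed point with constant multipliers $R^2$ and $\rho$. It belongs to the Julia set for some parameters and not for others.

By (3), strictly positive exponents cannot be replaced by non-negative ones in Theorem \ref{t:main}, even locally. We do not know whether a family as in Theorem \ref{t:example} can be an open subset of the space of all endomorphisms of degree $d$; by Corollary \ref{c:hyp}, it would contain no hyperbolic map. We do not treat measures with a negative exponent.

The proof of Theorem \ref{t:main} builds on two earlier ideas. The first is the uniqueness criterion for graphs of Bianchi--Ji--Xie \cite[Proposition 3.1]{BJX26}. The second is the argument by which Berteloot and Buff \cite[Section 3]{BB25} show that a repelling cycle in the Julia set stays repelling: otherwise, a set of positive $\mu_\lam$-measure would lie in its unstable manifold. They first move the parameter so that the cycle has no neutral multiplier, a step which is not available for a general measure. We replace it by a quantitative one. The two-constants theorem transports an \emph{exponential} rate of backward contraction from one parameter to another, and this excludes zero and negative exponents at once.

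\subsection{Organization of the paper}
Section \ref{s:families} describes the general setting and contains the precise form of Theorem \ref{t:main} and Corollary \ref{c:hyp}, which we prove in Section \ref{s:proof}. Theorem \ref{t:example} is proved in Section \ref{s:example}, which is independent of Section \ref{s:proof}. Appendix \ref{app} contains the proofs of two statements from Pesin theory, in the form that we need.

\section{Stable families of endomorphisms and polynomial-like maps}\label{s:families}

\subsection{The setting}
A polynomial-like map is a proper holomorphic map $U\to V$, where $U\Subset V\Subset\C^k$ are open and $V$ is convex. It has \emph{large topological degree} if its topological degree $d_t$ exceeds its dynamical degree $d^*_{k-1}$. We refer to \cite{DS03,DS10} and \cite[Sections 2.1 and 3.1]{BR22} for these maps and their holomorphic families. All the definitions of the introduction make sense for such families, with $\C^k$ in place of $\Pk$. Stability again means that $L$ is pluriharmonic.

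In Sections \ref{s:families} and \ref{s:proof} and in the appendix, $f$ is a stable family either of endomorphisms of $\Pk$ or of polynomial-like maps of large topological degree. The following facts hold in both cases.
\begin{itemize}
\item[\bf (F1)] We have $f_\lam^{-1}(J_\lam)=J_\lam$. The measure $\mu_\lam$ is expanding and gives no mass to pluripolar sets \cite{BD99,DS03,DS10}.
\item[\bf (F2)] There is an acritical equilibrium web $\cM$. See Theorem-Definition \ref{t:stable} and, for polynomial-like maps, \cite[Theorems C and 4.11]{B19}.
\end{itemize}

\subsection{The lamination}
We fix $\cM$ and set $\cK:=\Supp\cM$. This is a compact, hence equicontinuous, subset of $\cJ$, and
\begin{equation}\label{e:K}
\cF(\cK)=\cK,\qquad p_\lam(\cK)=J_\lam\quad\text{for all }\lam\in M.
\end{equation}
For a non-empty compact set $\Omega\subset M$, define continuous functions $\varphi_n^\Omega\colon\cK\to(-\infty,+\infty]$ by
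\[
\varphi^\Omega_n(\gamma):=\log\sup_{\lam\in\Omega}\big\|(D_{\gamma(\lam)}f_\lam^n)^{-1}\big\|.
\]
Our lamination consists of the graphs which are exponentially expanded at all parameters:
\begin{equation}\label{e:L}
\cL:=\Big\{\gamma\in\cK\colon\ \limsup_{n\to\infty}\frac1n\varphi_n^\Omega(\gamma)<0\ \text{ for every compact }\Omega\subset M\Big\}.
\end{equation}
It is enough to test the condition on an exhaustion of $M$, so $\cL$ is a Borel set. The chain rule gives $\cF(\cL)\subset\cL$.

\begin{theorem}\label{t:general}
Let $(f_\lam)_{\lam\in M}$ be a stable family of endomorphisms of $\Pk$ or of polynomial-like maps of large topological degree. Then all the conclusions of Theorem \ref{t:main} and Corollary \ref{c:hyp} hold, with $\cL$ given by \eqref{e:L}.
\end{theorem}

For polynomial-like maps, this also removes the restriction of \cite[Theorem 3.12]{BR22} to the parameters where $\log d^*_{k-1}(f_\lam)$ stays below the entropy of the measure.

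\section{Proof of Theorem \ref{t:general}}\label{s:proof}

By a \emph{web} we mean an $\cF$-invariant measure $\cN$ on $\cK$, and we write $\cN_\lam:=(p_\lam)_*\cN$. If $\cN$ is ergodic, so is every $\cN_\lam$. We first lift expanding measures to webs. We then show that all the slices of such a web are expanding, which is the main step.

\subsection{From expanding measures to webs}
We will use coordinates centred along the graphs of $\cK$. Fix $\lam_*\in M$ and a coordinate ball $B$ centred at $\lam_*$, whose double $2B$ is relatively compact in the coordinate chart. In the case of $\Pk$, attach to $\gamma\in\cK$ the first standard affine chart in which all the coordinates of $\gamma(\lam_*)$ have modulus at most $1$. By equicontinuity, if $B$ is small then the coordinates of $\gamma(\lam)$ have modulus at most $2$, for all $\gamma\in\cK$ and $\lam\in 2B$. In the polynomial-like case we use the coordinates of $\C^k$. Set
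\[
\psi_{\gamma,\lam}(u):=\gamma(\lam)+u,\qquad
g_{\gamma,\lam}:=\psi_{\cF\gamma,\lam}^{-1}\circ f_\lam\circ\psi_{\gamma,\lam},
\]
the sum being taken in the chart attached to $\gamma$. The maps $\psi_{\gamma,\lam}$ are uniformly bi-Lipschitz on $\B(1)$. There is $0<r<1/2$, independent of $\gamma$, such that $(\lam,u)\mapsto g_{\gamma,\lam}(u)$ is a holomorphic map $2B\times\B(2r)\to\B(1)$. It is a Borel function of $\gamma$, and $g_{\gamma,\lam}(0)=0$.

We call such a ball $B$ \emph{admissible}. Admissible balls cover $M$, and their definition involves only $f$ and $\cK$. We write
\[
A_\gamma(\lam):=D_0g_{\gamma,\lam},\qquad A^n_\gamma:=A_{\cF^{n-1}\gamma}\cdots A_{\cF\gamma}A_\gamma .
\]
The matrices $A_\gamma(\lam)$ are uniformly bounded, and $A_\gamma^n(\lam)$ represents $D_{\gamma(\lam)}f^n_\lam$ in bases of uniformly bounded distortion.

\begin{lemma}\label{l:hurwitz}
If $\gamma\in\cK$ meets $f^{-m}(f^n(C_f))$, then $\Gamma_\gamma\subset f^{-m}(f^n(C_f))$.
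\end{lemma}

\begin{proof}
Near each point of $\Gamma_\gamma$, the set $f^{-m}(f^n(C_f))$ is the zero set of a holomorphic function. Since $\cM(\cJ_s)=0$, the graph $\gamma$ is a limit of graphs avoiding this set. By Hurwitz's theorem, the parameters at which $\gamma$ meets it form an open and closed subset of $M$.
\end{proof}

Let $E_\lam$ be the set of $x\in J_\lam$ such that $\|(D_xf_\lam^n)^{-1}\|\to0$. It is a forward invariant Borel set, of full measure for every expanding measure of $f_\lam$. The uniqueness in the next lemma is a case of \cite[Proposition 3.1]{BJX26}, whose short proof we recall. The lemma after it is a variant of \cite[Corollary 3.2]{BJX26}.

\begin{lemma}\label{l:unique}
For every $\lam_0\in M$ and $x\in E_{\lam_0}$, there is exactly one graph $s_{\lam_0}(x)\in\cK$ with value $x$ at $\lam_0$. The map $s_{\lam_0}\colon E_{\lam_0}\to\cK$ is continuous, and $s_{\lam_0}\circ f_{\lam_0}=\cF\circ s_{\lam_0}$.
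\end{lemma}

\begin{proof}
Existence follows from \eqref{e:K}. Suppose that two distinct graphs $\gamma,\gamma'\in\cK$ take the value $x$ at $\lam_0$. Restrict them to a holomorphic disc $t\mapsto\lam(t)$, with $\lam(0)=\lam_0$, on which they differ. By equicontinuity, the maps $u_n(t):=\psi^{-1}_{\cF^n\gamma,\lam(t)}\big(\cF^n\gamma'(\lam(t))\big)$ are defined and bounded by $r$ on a disc $|t|<\epsilon$ independent of $n$. Write $u_0(t)=t^mv+O(t^{m+1})$ with $m\geq1$ and $v\ne0$. Since $u_{n+1}(t)=g_{\cF^n\gamma,\lam(t)}(u_n(t))$, we get $u_n(t)=t^mA^n_\gamma(\lam_0)v+O(t^{m+1})$. By Cauchy's estimates the sequence $A_\gamma^n(\lam_0)v$ is bounded, which contradicts $x\in E_{\lam_0}$. The last two assertions follow from uniqueness, since $\cK$ is compact and invariant.
\end{proof}

In particular, every expanding measure $\nu$ of $f_{\lam_0}$ is the slice at $\lam_0$ of the ergodic web $(s_{\lam_0})_*\nu$.

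\begin{lemma}\label{l:lift}
Take $\sigma\in\cK$, $\lam\in M$, and $y\in f_\lam^{-1}(\sigma(\lam))$. There is $\sigma'\in\cK$ with $\sigma'(\lam)=y$ and $\cF\sigma'=\sigma$.
\end{lemma}

\begin{proof}
As $\mu_\lam(E_\lam)=1$, there are $\sigma_j\to\sigma$ in $\cK$ with $\sigma_j(\lam)\in E_\lam$. The map $f_\lam$ is open, so there are $y_j\to y$ with $f_\lam(y_j)=\sigma_j(\lam)$. By \textbf{(F1)} and \eqref{e:K}, there is $\sigma'_j\in\cK$ with $\sigma_j'(\lam)=y_j$. Lemma \ref{l:unique} gives $\cF\sigma_j'=\sigma_j$. We take for $\sigma'$ any limit value of $(\sigma_j')$.
\end{proof}

\subsection{Propagation of the positivity of the exponents}\label{ss:positivity}

\begin{proposition}\label{p:key}
Let $\cN$ be an ergodic web. If $\cN_{\lam_0}$ is expanding for some $\lam_0\in M$, then $\cN_\lam$ is expanding for every $\lam\in M$.
\end{proposition}

In the next three lemmas, $\cN$ and $\lam_0$ are as in this statement, and $B$ is any admissible ball containing $\lam_0$. For a ball $B'\subset B$ we set
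\[
\omega_n^{B'}(\gamma):=\log\sup_{\lam\in B'}\|A^n_\gamma(\lam)^{-1}\|.
\]
Each of these functions is bounded from below, and $\omega^{B'}_{n+m}\le\omega_n^{B'}+\omega_m^{B'}\circ\cF^n$.

\begin{lemma}\label{l:integrable}
The functions $\omega_n^{B'}$ are $\cN$-integrable.
\end{lemma}

\begin{proof}
It suffices to consider $\omega_1^B$. The exponents of $\cN_{\lam_0}$ are finite, so $\gamma\mapsto\log|\det A_\gamma(\lam_0)|$ is integrable. By Lemma \ref{l:hurwitz}, for almost every $\gamma$ the function $\det A_\gamma$ does not vanish on $2B$. If $C$ is a large constant, $v_\gamma:=C-\log|\det A_\gamma|$ is then positive and pluriharmonic on $2B$. Harnack's inequality gives $\sup_Bv_\gamma\le C'v_\gamma(\lam_0)$, with $C'$ independent of $\gamma$. We conclude by the inequality $\|A^{-1}\|\le\|A\|^{k-1}/|\det A|$.
\end{proof}

Let $(\hat\cK,\hat\cF,\hat\cN)$ be the natural extension of $(\cK,\cF,\cN)$. Its points are the sequences $\hat\gamma=(\gamma_n)_{n\in\mathbb Z}$ in $\cK$ with $\cF\gamma_n=\gamma_{n+1}$, and it is ergodic. The next two lemmas are proved in Appendix \ref{app}. The first is a version of \cite[Propositions 4.2 and 4.3]{BBD18} and \cite[Proposition A.1]{BR22} for webs which may charge $\cJ_s$.

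\begin{lemma}\label{l:branches}
There are a ball $B_0\Subset B$ centred at $\lam_0$ and $a>0$ with the following properties.
\begin{enumerate}
\item For $\cN$-almost every $\gamma$, we have $\lim_n n^{-1}\omega_n^{B_0}(\gamma)<0$.
\item For $\hat\cN$-almost every $\hat\gamma$, there are $\eta,C>0$ and holomorphic maps $\tau_n\colon B_0\times\B(\eta)\to\B(r)$ such that $\tau_0(\lam,u)=u$ and, for all $n\geq 1$,
\[
g_{\gamma_{-n},\lam}(\tau_n(\lam,u))=\tau_{n-1}(\lam,u)\quad\text{and}\quad|\tau_n|\le Ce^{-an}.
\]
\end{enumerate}
\end{lemma}

The second is a form of the unstable manifold theorem, see \cite{RS80}. Let $W^u_\lam(\hat\gamma)$ be the set of points $y_0$ admitting a backward orbit $(y_{-n})_{n\geq0}$ under $f_\lam$ with
\[
\limsup_{n\to\infty}\frac1n\log\dist\big(y_{-n},\gamma_{-n}(\lam)\big)<0.
\]

\begin{lemma}\label{l:unstable}
If $\lam_1\in B$ and $\cN_{\lam_1}$ is not expanding, then $W^u_{\lam_1}(\hat\gamma)$ is pluripolar for $\hat\cN$-almost every $\hat\gamma$.
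\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:key}]
The manifold $M$ is connected and covered by admissible balls. So it is enough to prove that $\cN_{\lam_1}$ is expanding whenever $\lam_0$ and $\lam_1$ lie in the same admissible ball $B$. Suppose that it is not, and fix $\hat\gamma$ satisfying the conclusions of Lemmas \ref{l:branches}(2) and \ref{l:unstable}. The set
\[
\mathcal A:=\big\{\sigma\in\cK\colon\ \sigma(\lam)\in\psi_{\gamma_0,\lam}(\B(\eta))\text{ for all }\lam\in\overline{B_0}\big\}
\]
is an open neighbourhood of $\gamma_0$ in $\cK=\Supp\cM$. Hence $\mu_{\lam_1}(p_{\lam_1}(\mathcal A))\geq\cM(\mathcal A)>0$. We will show that
\begin{equation}\label{e:inclusion}
p_{\lam_1}(\mathcal A)\subset W^u_{\lam_1}(\hat\gamma).
\end{equation}
Since the right-hand side is pluripolar, this contradicts \textbf{(F1)}.

Fix $\sigma\in\mathcal A$ and define, for $\lam\in B_0$,
\[
\sigma_{-n}(\lam):=\psi_{\gamma_{-n},\lam}\Big(\tau_n\big(\lam,\psi_{\gamma_0,\lam}^{-1}(\sigma(\lam))\big)\Big).
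\]
Then $\sigma_0=\sigma$ and $f_\lam(\sigma_{-n}(\lam))=\sigma_{-n+1}(\lam)$ on $B_0$. Since $\tau_n(\lam,\cdot)$ represents a right inverse of $f_\lam^n$, the point $\sigma_{-n}(\lam)$ is not critical for $f_\lam$ when $n\geq1$.

We claim that every $\sigma_{-n}$ extends to an element of $\cK$. Assume this for $\sigma_{-n+1}$. Lemma \ref{l:lift} gives $\sigma'\in\cK$ with $\sigma'(\lam_0)=\sigma_{-n}(\lam_0)$ and $\cF\sigma'=\sigma_{-n+1}$. As $f$ is injective near $(\lam_0,\sigma_{-n}(\lam_0))$, the maps $\sigma'$ and $\sigma_{-n}$ agree near $\lam_0$, hence on $B_0$. The claim follows by induction.

Any limit value of $(\sigma_{-n},\gamma_{-n})$ in the compact space $\cK\times\cK$ is a pair of maps which agree on $B_0$, hence on $M$. So $\dist(\sigma_{-n},\gamma_{-n})\to0$ uniformly on $2B$. For $n$ large,
\[
u_n(\lam):=\psi^{-1}_{\gamma_{-n},\lam}(\sigma_{-n}(\lam))
\]
is therefore a holomorphic map $2B\to\B(1)$, and $|u_n|\le Ce^{-an}$ on $B_0$. We apply the two-constants theorem to the subharmonic function $\log|u_n|$, on a complex line through $\lam_0$ and $\lam_1$. It gives $\alpha>0$, depending only on $B$, $B_0$, and $\lam_1$, such that
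\[
|u_n(\lam_1)|\le (Ce^{-an})^\alpha\quad\text{for all large }n.
\]
Thus the backward orbit $(\sigma_{-n}(\lam_1))_{n\geq 0}$ shows that $\sigma(\lam_1)\in W^u_{\lam_1}(\hat\gamma)$. This proves \eqref{e:inclusion}.
\end{proof}

\subsection{Properties of the lamination and hyperbolic sets}

\begin{corollary}\label{c:full}
If $\cN$ is an ergodic web with one expanding slice, then $\cN(\cL)=1$.
\end{corollary}

\begin{proof}
By Proposition \ref{p:key}, Lemma \ref{l:branches}(1) applies at every parameter. So $M$ is covered by countably many balls on each of which, for almost every $\gamma$, the norm $\|(D_{\gamma(\lam)}f^n_\lam)^{-1}\|$ decays exponentially and uniformly in $\lam$. Every compact set is covered by finitely many of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general}]
We begin with the four assertions of Theorem \ref{t:main}.

(1) By \eqref{e:L} we have $p_\lam(\cL)\subset E_\lam$ for every $\lam$. By Lemma \ref{l:unique}, $p_\lam$ is injective on $\cL$ and has the continuous inverse $s_\lam$. The set $X_\lam=s_\lam^{-1}(\cL)$ is Borel.

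(2) and (3). Let $\nu$ be an expanding measure of $f_\lam$ and $\cN:=(s_\lam)_*\nu$. Corollary \ref{c:full} gives $\nu(X_\lam)=\cN(\cL)=1$. The measure $(h_{\lam,\lam'})_*\nu=\cN_{\lam'}$ is expanding by Proposition \ref{p:key}. The inverse correspondence is induced by $h_{\lam',\lam}$.

(4) Since $\cF^{-1}(\cJ_s)=\cJ_s$, the set $\cL\setminus\cJ_s$ is forward invariant. If $\gamma$ belongs to it, then $\gamma(\lam)$ has $d_t$ distinct preimages, and Lemma \ref{l:lift} gives $d_t$ distinct preimages of $\gamma$ in $\cK$. They are not in $\cJ_s$. In particular they avoid $C_f$, so they are in $\cL$ by the chain rule. By (1), $\gamma$ has no other preimage in $\cL$. So $\cL\setminus\cJ_s$ is a dynamical lamination. By Lemma \ref{l:hurwitz}, $p_\lam(\cL\cap\cJ_s)$ is contained in the grand orbit of $C_{f_\lam}$. An invariant measure which does not charge the postcritical set does not charge this grand orbit, and we conclude by (2).

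We now prove Corollary \ref{c:hyp}. Let $E\subset J_{\lam_0}$ be hyperbolic. The set $\cK_E:=\cK\cap p_{\lam_0}^{-1}(E)$ is compact and forward invariant, and its elements avoid $C_f$ by Lemma \ref{l:hurwitz}. Fix a compact set $\Omega\subset M$. The functions $\varphi_n:=\varphi_n^\Omega$ are finite and continuous on $\cK_E$, they form a subadditive sequence, and $\varphi_n/n$ is uniformly bounded.

We claim that $\max_{\cK_E}\varphi_n<0$ for some $n$. The argument is classical. If the claim fails, choose $\gamma^n\in\cK_E$ with $\varphi_n(\gamma^n)\ge0$, and let $\cN$ be a limit value of $n^{-1}\sum_{j<n}\delta_{\cF^j\gamma^n}$. This is a web on $\cK_E$. For fixed $m$, subadditivity gives $\varphi_n\le m^{-1}\sum_{j<n}\varphi_m\circ\cF^j+C_m$, with $C_m$ independent of $n$. Hence $\int\varphi_m\,d\cN\ge0$ for every $m$. On the other hand, every ergodic component of $\cN$ has an expanding slice at $\lam_0$, so $\cN(\cL)=1$ by Corollary \ref{c:full}. Fatou's lemma then gives $\limsup_m m^{-1}\int\varphi_m\,d\cN<0$, a contradiction.

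As $\Omega$ is arbitrary, the claim and subadditivity show that $\cK_E\subset\cL$, and that $h_{\lam_0,\lam}(E)=p_\lam(\cK_E)$ is hyperbolic for all $\lam$. If $E=J_{\lam_0}$, then $\cK_E=\cK$ and $p_\lam(\cK_E)=J_\lam$.
\end{proof}

\section{Proof of Theorem \ref{t:example}}\label{s:example}

The family \eqref{e:family} is a skew product over a polynomial with a Cantor Julia set. The invariant fibre $\{z=0\}$ contains a Siegel disc, and the dynamics on this fibre does not depend on $\lam$. Over all the other points of the Cantor set the critical points escape, and this makes the family stable. Backward iteration deposits on the Siegel disc a union of invariant circles contained in $J_\lam$. The radii of these circles depend on $\lam$, and they can cross or vanish.

\subsection{The family}
Set $Q(w):=\rho w+w^d$. Its filled Julia set $K_Q$ lies in $\overline{\D(2)}$. By Siegel's theorem, $Q$ has a Siegel disc $\Delta\ni 0$, with a biholomorphism $\phi\colon\Delta\to\D(1)$ such that $\phi\circ Q=\rho\phi$. We write $\Delta_t:=\{|\phi|<t\}$. Let $\Pi$ be the closure of the union of the critical orbits of $Q$ in $\C$. Set $S:=\{0\}$ if $d\ge3$ and $S:=\{0,-1\}$ if $d=2$.

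\begin{lemma}
We have $\Pi\subset K_Q\setminus S$.
\end{lemma}

\begin{proof}
Recall that $\partial\Delta\subset\Pi$, see \cite[\S 11]{Mi06}. The multiplications by the $(d-1)$-th roots of unity commute with $Q$, preserve $\Delta$, and permute the critical points transitively. If one critical orbit escaped or entered $\Delta$, all of them would, and $\Pi$ could not contain $\partial\Delta$. So $\Pi\subset K_Q\setminus\Delta$.

When $d=2$, the theorem of Douady, Ghys, Herman, and \'Swi\c{a}tek on rotation numbers of bounded type states that $\partial\Delta$ is a Jordan curve containing the critical point \cite{Do87}. Then $\Pi=\partial\Delta$, and $Q$ acts on this curve without fixed points, since $\phi$ extends to a homeomorphism of $\overline\Delta$. As $Q(-1)=1-\rho$ is fixed, we have $-1\notin\Pi$.
\end{proof}

Fix $0<\eta<1/4$ such that $\dist(\Pi,S)\ge2\eta$ and $\D(4\eta)\subset\Delta_{1/2}$, and set $M:=\D(\eta)$. We write \eqref{e:family} as $f_\lam(z,w)=(P(z),Q_{z,\lam}(w))$, where
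\[
P(z):=R^2(z-z^d),\qquad Q_{z,\lam}(w):=Q(w)+Rz(w-\lam).
\]
The homogeneous part of degree $d$ of $f_\lam$ vanishes only at the origin, so $f_\lam$ extends to an endomorphism of $\mathbb P^2$. From now on $R$ is sufficiently large in terms of $d$ and $\eta$, and all implicit constants depend only on $d$ and $\eta$. We write $(z_n,w_n):=f^n_\lam(z,w)$, and say that $(z,w)$ \emph{escapes} if $|w_n|\to\infty$.

The set $P^{-1}(\D(2))$ is the union of $d$ disjoint topological discs $D_a\ni a$, indexed by the roots $a$ of $z-z^d$. Each has diameter $O(R^{-2})$ and is mapped biholomorphically onto $\D(2)$. So the Julia set $J_P$ is a Cantor set contained in $\bigcup_aD_a$, we have $P'\neq0$ on $J_P$, and each $D_a$ contains exactly one fixed point of $P$. Moreover,
\begin{equation}\label{e:base}
|z|\le 2R^{-2}|P(z)|\quad\text{for } z\in D_0.
\end{equation}
We denote by $z_*$ the fixed point in $D_1$.

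We use two results of Jonsson on polynomial skew products \cite{J99}, see also \cite{AB23}. For $z\in J_P$, set $G_\lam(z,w):=\lim d^{-n}\log^+|w_n|$, and let $J_{z,\lam}$ be the boundary of the set of $w\in\C$ such that $(z,w)$ does not escape. Let $\mu_P$ be the equilibrium measure of $P$ and $L_P$ its Lyapunov exponent. Then
\begin{equation}\label{e:jonsson}
J_\lam=\overline{\bigcup_{z\in J_P}\{z\}\times J_{z,\lam}},\qquad
L(\lam)=L_P+\log d+\int\sum_{Q_{z,\lam}'(c)=0}G_\lam(z,c)\,d\mu_P(z).
\end{equation}

\subsection{Escaping points and stability}

\begin{lemma}\label{l:escape}
Take $\lam\in M$ and $z\in J_P\setminus D_0$. Then $(z,w)$ escapes if either
\begin{enumerate}
\item $w$ is a critical point of $Q_{z,\lam}$, or
\item $|w|\le3$ and $\dist(w-\lam,S)\ge\eta/8$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $T:=(10R)^{1/(d-1)}$. If $|w_n|\ge T$ then $|w_{n+1}|\ge(10R-1-4R)|w_n|\ge2|w_n|$. So it is enough to find $n$ with $|w_n|\ge T$. Note that $|z|=1+O(R^{-2})$.

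In case (1) we have $d\,w^{d-1}=-(\rho+Rz)$, and $w_1=(1-1/d)(\rho+Rz)w-Rz\lam$. Hence $|w_1|\gtrsim R^{d/(d-1)}$, and $|w_1|>T$.

In case (2) we have $w_1=Rz(w-\lam)+O(1)$, so $|w_1|\gtrsim R$. This gives $|w_1|>T$ if $d\ge3$. If $d=2$, then $z=1+O(R^{-2})$ and $z_1=b+O(R^{-2})$ with $b\in\{0,1\}$. Therefore
\[
w_2=w_1(w_1+Rz_1)+O(R)=R^2(w-\lam)(w-\lam+b)+O(R).
\]
It follows that $|w_2|\gtrsim R^2$, and $|w_2|>T$.
\end{proof}

By \eqref{e:base}, every $z\in J_P\cap D_0$ other than $0$ has a first time $n(z)\ge1$ at which its orbit is outside $D_0$. Until that time, the dynamics in the fibres stays close to that of $Q$.

\begin{lemma}\label{l:shadow}
Take $\lam\in M$, $z\in (J_P\cap D_0)\setminus\{0\}$, $v\in K_Q$, and $w=v+O(R|z|)$. For $n=n(z)$ we have $w_n=Q^n(v)+O(1/R)$.
\end{lemma}

\begin{proof}
Let $\ell\geq1$ be a Lipschitz constant of $Q$ on $\overline{\D(3)}$, and $e_j:=|w_j-Q^j(v)|$. If $e_j\le1$ then $|w_j|\le3$, and $e_{j+1}\le\ell e_j+4R|z_j|$. By \eqref{e:base}, we have $|z_i|\le2(2R^{-2})^{n-i}$ for $i\le n$. By induction on $j\le n$ we get
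\[
e_j\le\ell^je_0+4R\sum_{i<j}\ell^{j-1-i}|z_i|\lesssim R\sum_{i\ge1}(2\ell R^{-2})^i\lesssim 1/R,
\]
where the implicit constants are independent of $j$ and $n$. In particular, the condition $e_j\le1$ holds at every step.
\end{proof}

\begin{proposition}\label{p:stable}
For every $\lam\in M$, every $z\in J_P\setminus\{0\}$, and every critical point $c$ of $Q_{z,\lam}$, the point $(z,c)$ escapes. The family $(f_\lam)_{\lam\in M}$ is stable.
\end{proposition}

\begin{proof}
For $z\notin D_0$ we use Lemma \ref{l:escape}(1). For $z\in D_0$ we have $R|z|=O(1/R)$, and the equation $d\,c^{d-1}=-(\rho+Rz)$ shows that $c$ is at distance $O(R|z|)$ from a critical point of $Q$. By Lemma \ref{l:shadow}, at time $n=n(z)$ the second coordinate $w_n$ of the orbit of $(z,c)$ is at distance $O(1/R)$ from $\Pi$. So $|w_n|\le3$ and $\dist(w_n-\lam,S)\ge\eta/2$, and Lemma \ref{l:escape}(2) applies to $(z_n,w_n)$.

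The critical points $c$ do not depend on $\lam$. If $z\ne0$, then $\lam\mapsto G_\lam(z,c)$ is harmonic on $M$, being locally the uniform limit of the harmonic functions $d^{-n}\log|w_n|$. If $z=0$, it vanishes identically. By \eqref{e:jonsson}, $L$ is harmonic.
\end{proof}

\begin{proposition}\label{p:origin}
The set $\Sigma:=\{\lam\in M\colon(0,0)\in J_\lam\}$ is closed in $M$. It contains $0$ and does not contain $\eta/2$.
\end{proposition}

\begin{proof}
The family is stable, so $J_\lam=p_\lam(\cK)$ for a compact set of graphs $\cK$, see \eqref{e:K}. Hence $\Sigma$ is closed.

For $\lam=0$ we have $f_0(z,0)=(P(z),0)$. The point $0$ is fixed by $Q_{z_*,0}$ with multiplier $\rho+Rz_*$. It is thus repelling, and $(z_*,0)\in J_0$ by \eqref{e:jonsson}. The successive preimages $z_{-n}$ of $z_*$ in $D_0$ tend to $0$, and $(z_{-n},0)\in J_0$ by total invariance. So $0\in\Sigma$.

Now let $\lam=\eta/2$, and choose $t>0$ with $\Delta_t\subset\D(\eta/4)$. Take $z\in(J_P\cap D_0)\setminus\{0\}$ and $w\in\Delta_t$. Since $\Delta_t$ is $Q$-invariant, Lemma \ref{l:shadow} with $v=w$ gives $|w_n|\le3\eta/8$ for $n=n(z)$. Hence $\eta/8\le|w_n-\lam|\le\eta$, and $(z,w)$ escapes by Lemma \ref{l:escape}(2). So $J_{z,\lam}\cap\Delta_t=\emptyset$. This also holds for $z=0$, because $J_{0,\lam}=\partial K_Q$. By \eqref{e:jonsson}, the open set $D_0\times\Delta_t$ is disjoint from $J_\lam$.
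\end{proof}

\subsection{Collisions in the Siegel disc}

\begin{proposition}\label{p:nowhere}
The family $(f_\lam)_{\lam\in M}$ has no conjugating holomorphic motion of the Julia sets over any disc $U\subset M$.
\end{proposition}

\begin{proof}
We first describe the backward orbits which converge to the Siegel disc. Take $(z,w)\in\D(2)\times\Delta_{3/4}$, and let $z'$ be the preimage of $z$ in $D_0$. Since $R|z'|=O(1/R)$, Rouch\'e's theorem shows that $Q_{z',\lam}(w')=w$ has a unique solution $w'\in\Delta_{7/8}$, and that it is simple. We have $|Q(w')-w|\leq 4R|z'|$, hence
\[
\rho\phi(w')=\phi(w)+O(R|z'|).
\]
This defines an inverse branch $g_\lam(z,w):=(z',w')$ of $f_\lam$, holomorphic in $(\lam,z,w)$. By \eqref{e:base}, the errors along an orbit of $g_\lam$ decrease geometrically and have sum $O(1/R)$. So, for $w\in\Delta_{1/2}$, all the points $(z_{-j},w_{-j}):=g_\lam^j(z_*,w)$ are defined, and
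\begin{equation}\label{e:Phi}
z_{-j}\to0,\qquad\rho^j\phi(w_{-j})\to\Phi_\lam(w)=\phi(w)+O(1/R)
\end{equation}
uniformly in $(\lam,w)$, for some holomorphic function $\Phi$. By Cauchy's estimates, $\Phi_\lam'$ does not vanish on $\D(3\eta)$.

The polynomial $Q_{z_*,\lam}$ has a repelling fixed point $w_*(\lam)=\lam+O(1/R)$, holomorphic in $\lam\in M$. The function $w_*$ is not constant, so neither is the multiplier $\kappa(\lam)=\rho+Rz_*+d\,w_*(\lam)^{d-1}$. The function $\xi_*(\lam):=\Phi_\lam(w_*(\lam))=\phi(\lam)+O(1/R)$ is not identically zero.

Suppose that $\cH$ is a conjugating holomorphic motion over $U$. Shrinking $U$, we can assume that $\xi_*$ has no zero in $U$. The set $\cH$ is compact, by the continuity of the motion and Montel's theorem. Since $J_P$ is totally disconnected, $z$ is constant along each graph in $\cH$. We also have the following property.

\smallskip
$(*)$ \emph{If $\gamma'$ is a holomorphic graph over $U$ avoiding $C_f$, and $\cF\gamma'\in\cH$, then $\gamma'\in\cH$.}
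\smallskip

\noindent Indeed, $\gamma'$ takes values in the Julia sets, so it meets some $\gamma''\in\cH$. The graphs $\cF\gamma'$ and $\cF\gamma''$ belong to $\cH$ and meet, so they are equal. As $f$ is locally injective along $\gamma'$, we get $\gamma'=\gamma''$.

Let $\lam\mapsto(z_*,w(\lam))$ be a graph in $\cH$ with $w(U)\subset\Delta_{1/2}$. By $(*)$, its images under the maps $g_\lam^j$ are in $\cH$. The powers of $\rho$ are dense in the unit circle and $\cH$ is closed, so \eqref{e:Phi} shows that
\begin{equation}\label{e:circles}
\Big(\lam\mapsto\big(0,\phi^{-1}(\zeta\,\Phi_\lam(w(\lam)))\big)\Big)\in\cH\quad\text{for all }|\zeta|=1.
\end{equation}

We now find two graphs of the form \eqref{e:circles} which cross. An element of $\cH$ meeting the graph $(z_*,w_*)$ is fixed by $\cF$, hence equal to this graph. The Julia set of $Q_{z_*,\lam}$ has no isolated point, so $(z_*,w_*)$ is a limit of other elements of $\cH$ with first coordinate $z_*$. After shrinking $U$, we can choose one of them, say $(z_*,w^0)$, such that $w^0(\lam)$ stays in a small neighbourhood of $w_*(\lam)$ where $Q_{z_*,\lam}$ is linearized by Koenigs' theorem. Let $w^n(\lam)$ be its successive preimages in this neighbourhood. By $(*)$ we have $(z_*,w^n)\in\cH$. Since $w^0-w_*$ has no zero, $\kappa^n\,(w^n-w_*)$ converges locally uniformly to a holomorphic function without zeros. Setting $\xi_n(\lam):=\Phi_\lam(w^n(\lam))$, we obtain
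\[
\log(\xi_n/\xi_*)=(c+o(1))\,\kappa^{-n}
\]
locally uniformly on $U$, where $c$ is holomorphic and has no zero.

Choose a path in $U$ along which the total change of $\arg\kappa$ is not zero. For $n$ large, the argument of $\log(\xi_n/\xi_*)$ changes by more than $2\pi$ along this path, so its real part takes both signs. Thus $|\xi_n|$ and $|\xi_*|$ agree at some $\lam'\in U$, but not identically. Set $\zeta:=\xi_n(\lam')/\xi_*(\lam')$. By \eqref{e:circles}, the graphs $(0,\phi^{-1}(\xi_n))$ and $(0,\phi^{-1}(\zeta\xi_*))$ belong to $\cH$. They are distinct and they meet over $\lam'$, a contradiction.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{t:example}]
For $v\in\C^{k-2}$ set $\mathbf P(v):=(P(v_1),\dots,P(v_{k-2}))$. Consider the maps $(z,w,v)\mapsto(f_\lam(z,w),\mathbf P(v))$, which extend to endomorphisms of $\Pk$ of degree $d$. Their measures of maximal entropy are $\mu_\lam\otimes\mu_P^{\otimes(k-2)}$. Their Julia sets are $J_\lam\times J_P^{k-2}$, where $J_\lam$ still denotes the Julia set of $f_\lam$. The sum of the exponents is $L(\lam)+(k-2)L_P$, so the family is stable by Proposition \ref{p:stable}. By Proposition \ref{p:origin}, there is $\lam_0\in\Sigma$ which is a limit of parameters outside $\Sigma$. Given $U\ni\lam_0$, we fix $\lam_1\in U\setminus\Sigma$.

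Along any holomorphic graph over $U$ with values in the Julia sets, $z$ and $v$ are constant. If $z=0$, the coordinate $w$ takes values in $K_Q$. By the open mapping theorem, it is constant if it meets $\partial K_Q$, which contains $\partial\Delta$. So if $w$ takes one value in $\Delta$, then all its values are in $\Delta$.

(1) Let $z\ne0$ be a fixed point of $P$. All the critical points of $Q_{z,\lam}$ escape, so this polynomial has $d$ distinct fixed points, all repelling. The $d-1$ non-zero fixed points of $Q$ have multiplier $d-(d-1)\rho$, and are repelling too. By \eqref{e:jonsson}, these points give $d^2-1$ fixed points of $f_\lam$ in $J_\lam$. The only other fixed point in $\C^2$ is the origin. So the Julia set in $\Pk$ contains $d^k$ fixed points at $\lam_0$, and $d^k-d^{k-2}$ at $\lam_1$.

(2) A holomorphic motion of the Julia sets over $U$ would restrict to a holomorphic motion of the plane sets $Y_\lam:=\{w\in\Delta\colon(0,w)\in J_\lam\}$. By the one-dimensional $\lam$-lemma \cite{MSS83}, $Y_{\lam_0}$ and $Y_{\lam_1}$ would be homeomorphic. The set $\phi(Y_\lam)$ is closed in $\D(1)$ and invariant under multiplication by $\rho$, hence under all rotations. As $0\notin Y_{\lam_1}$, each component of $\phi(Y_{\lam_1})$ is a circle or a round annulus. The component of $0$ in $\phi(Y_{\lam_0})$ is a point or a disc, hence simply connected. This is a contradiction.

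(3) Set $\nu:=\delta_{(0,0)}\otimes\mu_P^{\otimes(k-2)}$. This measure is mixing, has entropy $(k-2)\log d$, and is supported on the Julia set at $\lam_0$. Its exponents are $2\log R$, $0$, and $L_P>0$ with multiplicity $k-2$. If a critical point $(z,w,v)$ had an iterate in $\Supp\nu$, then $z$ and the $v_i$ would be in $J_P$, so $w$ would be critical for $Q_{z,\lam_0}$. But then the orbit of $(z,w)$ escapes or stays in $\{0\}\times\Pi$, and never reaches the origin. So $\nu$ gives no mass to the postcritical set.

Suppose that $\cL$ is as in the statement. For almost every $v$, it contains a unique graph passing through $(0,0,v)$ at $\lam_0$. This graph has the form $(0,w_v(\lam),v)$ with $w_v(\lam)\in\Delta$, and it depends measurably on $v$ by the Lusin--Souslin theorem. Invariance and disjointness give $w_{\mathbf P(v)}=Q\circ w_v$. The function $\xi(v):=\phi(w_v(\lam_1))$ thus satisfies $\xi\circ\mathbf P=\rho\,\xi$, and it does not vanish because $\lam_1\notin\Sigma$. This is impossible, since $\rho\ne1$ and $\mu_P^{\otimes(k-2)}$ is mixing. (For $k=2$ the relation simply reads $\xi=\rho\xi$.)

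(4) The graphs with $v=0$ of a conjugating motion would form a conjugating motion for $(f_\lam)$. This is excluded by Proposition \ref{p:nowhere}.
\end{proof}

\appendix

\section{Inverse branches and unstable sets}\label{app}

We keep the notation of Section \ref{ss:positivity}. Both proofs follow standard lines.

\begin{proof}[Proof of Lemma \ref{l:branches}]
The sequence $n^{-1}\int\log\|A^n_\gamma(\lam_0)^{-1}\|\,d\cN$ converges to the opposite of the smallest exponent of $\cN_{\lam_0}$. So its $N$-th term is negative for some $N$. By Lemma \ref{l:integrable} and dominated convergence, there is a ball $B_0\Subset B$ centred at $\lam_0$ such that $\omega:=\omega_N^{B_0}$ has a negative integral, which we denote by $-3\epsilon$. Assertion (1) follows from Kingman's subadditive ergodic theorem.

The maps $g^N_{\gamma,\lam}:=g_{\cF^{N-1}\gamma,\lam}\circ\dots\circ g_{\gamma,\lam}$ are defined on a fixed ball, on which their second derivatives are uniformly bounded and the partial compositions take values in $\B(r)$. Recall that $\omega$ is bounded from below. So there is $c_1>0$ such that, if $\omega(\gamma)<\infty$ and $\lam\in B_0$, the ball $\B(c_1e^{-\omega(\gamma)})$ lies in this fixed ball and $\mathrm{id}-A_\gamma^N(\lam)^{-1}g^N_{\gamma,\lam}$ is $(1-e^{-\epsilon})$-Lipschitz on it. Set $c:=c_1e^{-\epsilon}$. By the contraction principle, $g^N_{\gamma,\lam}$ has an inverse branch on $\B(ce^{-2\omega(\gamma)})$ which fixes $0$, is $e^{\omega(\gamma)+\epsilon}$-Lipschitz, and is holomorphic in $(\lam,u)$.

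By Birkhoff's theorem for $\hat\cF^{-N}$, for almost every $\hat\gamma$ and every $0\le j<N$, the averages $m^{-1}\sum_{i=1}^m\omega(\gamma_{-j-iN})$ have a finite limit. By the ergodicity of $\hat\cF$, the mean of these $N$ limits is $-3\epsilon$. Choose $j$ for which the limit is at most $-3\epsilon$, and set $t_i:=\omega(\gamma_{-j-iN})$. Then $t_m=o(m)$. So there are $C_1,\eta_1>0$ such that, for all $m\geq0$,
\[
\exp\sum_{i=1}^m(t_i+\epsilon)\le C_1e^{-\epsilon m}\quad\text{and}\quad \eta_1C_1e^{-\epsilon m}\le ce^{-2t_{m+1}}.
\]
The inverse branches of $g^N_{\gamma_{-j-iN},\lam}$, for $i=1,\dots,m$, can therefore be composed on $B_0\times\B(\eta_1)$, and the composition is bounded by $\eta_1C_1e^{-\epsilon m}$.

Almost surely $\omega_1^B(\gamma_{-i})<\infty$ for all $i$. So, for $\eta$ small, the inverse branches fixing $0$ of $g_{\gamma_{-1},\lam},\dots,g_{\gamma_{-j},\lam}$ can be composed on $B_0\times\B(\eta)$, with final values in $\B(\eta_1)$. This defines $\tau_n$ for $n\le j$ and for $n=j+mN$. The other $\tau_n$ are obtained from these by applying fewer than $N$ of the uniformly Lipschitz maps $g_{\gamma,\lam}$. Assertion (2) follows, with $a=\epsilon/N$.
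\end{proof}

\begin{proof}[Proof of Lemma \ref{l:unstable}]
We use the Lyapunov--Perron method. For $n\ge1$, write $g_{\gamma_{-n},\lam_1}=A_n+H_n$, where $A_n$ is the linear part. On $\B(r)$ we have
\begin{equation}\label{e:quadratic}
|H_n(u)-H_n(u')|\lesssim\max(|u|,|u'|)\,|u-u'|.
\end{equation}
For $m\ge n\ge0$, set $T_{n,m}:=A_{n+1}\cdots A_m$ and $T_{m,n}:=T_{n,m}^{-1}$. By Lemma \ref{l:integrable}, the functions $\log\|A_\gamma(\lam_1)^{\pm1}\|$ are integrable. So the two-sided Oseledets theorem and the Oseledets--Pesin reduction apply, see \cite[Chapter 3]{BP07}. For almost every $\hat\gamma$ they give splittings $\C^k=E_n^+\oplus E_n^-$, with $T_{n,m}E^\pm_m=E^\pm_n$, corresponding to the strictly positive and to the non-positive exponents. By assumption, $\dim E_n^+<k$. Let $\pi_n^\pm$ be the associated projections, and $\chi$ the smallest strictly positive exponent (or $\chi=1$ if there is none). For every $\epsilon>0$ there is $C_\epsilon=C_\epsilon(\hat\gamma)$ such that
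\begin{equation}\label{e:dichotomy}
\|T_{n,m}\pi_m^+\|\le C_\epsilon e^{\epsilon n-\chi(n-m)}\ \text{ for }n\ge m,\qquad
\|T_{n,m}\pi^-_m\|\le C_\epsilon e^{\epsilon m}\ \text{ for }m\ge n.
\end{equation}

Fix a rational number $0<b<\chi/2$, and set $\epsilon:=b/2$. Let $Y_N$ be the Banach space of sequences $u=(u_n)_{n\ge N}$ in $\C^k$ with $\|u\|:=\sup e^{bn}|u_n|<\infty$. For $N$ such that $2e^{-bN}<r$, set
\[
Z_{b,N}:=\{u\in Y_N\colon\ \|u\|\le1\text{ and }u_n=A_{n+1}u_{n+1}+H_{n+1}(u_{n+1})\text{ for all }n\ge N\}.
\]
For $u\in Z_{b,N}$ and $m\ge n\ge N$ we have
\[
u_n=T_{n,m}u_m+\sum_{j=n}^{m-1}T_{n,j}H_{j+1}(u_{j+1}).
\]
Apply $\pi_n^-$ and let $m\to\infty$; the first term tends to $0$ by \eqref{e:dichotomy}. Then write the same identity for the pair $(N,n)$ in place of $(n,m)$, and apply $T_{n,N}\pi_N^+$. Combining the two results gives $u_n=T_{n,N}\pi_N^+u_N+\mathcal S(u)_n$, where
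\[
\mathcal S(u)_n:=\sum_{j\ge n}T_{n,j}\pi_j^-H_{j+1}(u_{j+1})-\sum_{j=N}^{n-1}T_{n,j}\pi_j^+H_{j+1}(u_{j+1}).
\]
So $\mathrm{id}-\mathcal S$ maps $Z_{b,N}$ into the subspace $\mathcal E:=\{(T_{n,N}e)_{n\ge N}\colon e\in E_N^+\}$ of $Y_N$, whose dimension is less than $k$.

For any $u,u'\in Y_N$ of norm less than $2$, \eqref{e:quadratic}, \eqref{e:dichotomy}, and the inequality $\chi>2b$ give
\[
e^{bn}|\mathcal S(u)_n-\mathcal S(u')_n|\lesssim e^{bn}\Big(\sum_{j\ge n}e^{(\epsilon-2b)j}+\sum_{j=N}^{n-1}e^{\epsilon n-\chi(n-j)-2bj}\Big)\|u-u'\|\lesssim e^{-bn/2}\|u-u'\|,
\]
with constants independent of $n$ and $N$. For $N$ large, $\mathcal S$ is thus $1/2$-Lipschitz from the ball $\{\|u\|<2\}$ to $Y_N$. It is holomorphic, since it is bounded and its coordinates are holomorphic. Hence $\mathrm{id}-\mathcal S$ is a biholomorphism from this ball onto an open set. It follows that $Z_{b,N}$ is contained in a holomorphic image of an open subset of $\mathcal E$. The same is then true of
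\[
W_{b,N}:=\big\{f_{\lam_1}^N\big(\psi_{\gamma_{-N},\lam_1}(u_N)\big)\colon u\in Z_{b,N}\big\},
\]
where, in the polynomial-like case, we keep only the $u$ for which the expression is defined. So $W_{b,N}$ lies in a countable union of complex submanifolds of dimension less than $k$, and is pluripolar.

Finally, every point of $W^u_{\lam_1}(\hat\gamma)$ belongs to $W_{b,N}$ for some $b$ and all sufficiently large $N$. So $W^u_{\lam_1}(\hat\gamma)$ is contained in a countable union of pluripolar sets.
\end{proof}

\end{document}
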